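\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fancybox}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\newenvironment{algbox}{\noindent\begin{Sbox}\begin{minipage}{6.3in}}{\end{minipage}\end{Sbox}\fbox{\TheSbox}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Optimal Sparse Cholesky Factors and a Linear Time Solver\\ for SDD Linear Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, after its indices are reordered, every $n\times n$ nonsingular symmetric diagonally dominant (SDD) matrix with non-positive off-diagonal entries has an $\eps$-approximation $U^TU$ in which $U$ is triangular and has $O(n/\eps^2)$ nonzero entries. Substitution with $U$ takes depth $O(\eps^{-1}\log n)$. Both bounds are optimal for $\eps\ge n^{-1/2}$. For constant $\eps$ they give an approximate inverse with $O(n)$ work and $O(\log n)$ depth.

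We also give a randomized algorithm that solves any SDD system with $m$ nonzero entries to accuracy $\eps$ in expected time $O(m\log\eps^{-1})$, preprocessing included. Its main ingredient is a linear time procedure that partitions a bounded degree graph into sets of small effective resistance diameter.
\end{abstract}

\section{Introduction}

The time needed to solve a symmetric diagonally dominant (SDD) linear system has fallen steadily since the nearly linear time algorithm of Spielman and Teng \cite{ST14}. For a matrix of dimension $n$ with $m$ nonzero entries, the best earlier bound we know for accuracy $\eps$ is the expected time $O(m(\log\log n)^{O(1)}\log\eps^{-1})$ of Jambulapati and Sidford \cite{JS25}.

Lee, Peng and Spielman \cite{LPS15} showed that linear time is possible if preprocessing is free. They proved that every SDDM matrix, meaning a nonsingular SDD matrix with non-positive off-diagonal entries, has a constant-factor approximate Cholesky factorization with $O(n)$ nonzeros. By factoring a larger auxiliary matrix, they obtained an approximate inverse with $O(n)$ work and $O(\log n\,(\log\log n)^2)$ depth. Kyng et al.\ \cite{KLPSS16} remark that this depth can be lowered to $O(\log n\log\log n)$.

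We strengthen this in two ways. First, we determine the optimal size and depth of an approximate factorization. Every SDDM matrix has an $\eps$-approximate Cholesky factor with $O(n/\eps^2)$ nonzeros, for which substitution takes depth $O(\eps^{-1}\log n)$ (Theorem~\ref{thm:chol}). No auxiliary variables are used. Neither bound can be improved for $\eps\ge n^{-1/2}$ (Proposition~\ref{prop:lower}).

Second, we remove the cost of preprocessing. Every SDD system can be solved from scratch in expected time
\[
O(m\log\eps^{-1})
\]
(Theorem~\ref{thm:solver}). As in \cite{JS25}, the error is measured in mean square in the matrix norm.

The two results are proved independently. The first is an existence theorem. The algorithm of the second is sequential, has very large constants, and does not output a factorization. We do not know whether a factorization of linear size can itself be computed in linear time.

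The factorization is constructed in Section~\ref{sec:chol}. We never sparsify a Schur complement. We sample the rows of the exact Cholesky factor independently, and apply the theorem of Marcus, Spielman and Srivastava \cite{MSS15} once to the whole error matrix. The difficulty is that errors from the $\log n$ levels of the elimination add up, while making every level more accurate costs depth. We therefore correct each row by entries in much later columns. These cancel the accumulated error but create few new paths in the substitution.

The solver alternates between reducing the number of vertices, for which we use \cite{LPS15}, and reducing the number of edges by sampling. Sampling faces two obstacles. The first is that we must certify in linear time that most edges have small effective resistance. In Section~\ref{sec:cluster} we do this for unweighted graphs of bounded degree. We check that small sets expand, contract, and repeat with larger sets on the smaller graph. Section~\ref{sec:cores} extends this to weighted graphs.

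The second obstacle is that a sample of linear size approximates the graph badly in a few directions. A recursive solver that is accurate for the sample can thus be inaccurate for the graph, and asking it for more accuracy costs more than a constant factor. In Section~\ref{sec:solver} we instead keep only the part of its answer that can be trusted: the differences across a forest of heavy edges. We freeze those differences, contract the forest, and solve again with a smaller sample.

\section{Some Related Work}

The bound $O(n/\eps^2)$ is the analogue for Cholesky factors of the sparsification theorem of Batson, Spielman and Srivastava \cite{BSS12}. The linear-sized factorizations of \cite{LPS15,KLPSS16} are stated for constant $\eps$. The latter also cover connection Laplacians, which we do not treat. Kyng and Sachdeva \cite{KS16} obtain $O(m\eps^{-2}\log^3n)$ nonzeros by sampling alone. We take the elimination of strongly diagonally dominant blocks from \cite{LPS15}. Random walks through such blocks were used by Sachdeva and Zhao \cite{SZ23}. Our successive corrections are in the spirit of multilevel Monte Carlo \cite{Gil08}, and the conversion of a path count into a depth bound goes back to Golumbic \cite{Gol76}.

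For graphs with at least $n\log^{c}n$ edges, where $c$ is a large constant, linear time solvers were found by Koutis, Levin and Peng \cite{KLP12}. Preconditioners that are good only in expectation were introduced by Cohen et al.\ \cite{CKM14}, and Lemma~\ref{lem:precon} is a variant of their analysis. Jambulapati and Sidford \cite{JS25} combine these with expander-based routines, which they make affordable by first contracting the graph. We use that idea at every level of a recursion.

Partitions into sets of small resistance diameter are due to Alev, Anari, Lau and Oveis Gharan \cite{AALO18}, who derive them from mild expansion. Peng, Sachdeva, Zhang and Zhao \cite{PSZZ26} recently computed a nested, weighted version in nearly linear time. Our local test for expansion uses the truncated random walks of \cite{ST13}. The pattern of sampling edges, recursing, and filtering the remaining edges appears in \cite{KKT95,CLM15}. Our use of a maximum spanning tree follows Vaidya \cite{Vai90}. Freezing is a form of the Galerkin coarse correction used in multigrid, and it resembles recursive regularization and localization in stochastic optimization \cite{AZ18,FKT20}.

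\section{Background}

We write $\norm{x}_M^2=x^TMx$, and $A\approx_\eps B$ when $e^{-\eps}B\preceq A\preceq e^\eps B$. Depth refers to arithmetic circuits of fan-in two. Running times count operations on real numbers and ignore round-off. We assume that random numbers take unit time, and that, as in floating point, the binary exponent of a number is a machine word that can be read in unit time.

Graphs may have parallel edges, and loops are discarded. For a set $X$ of weighted edges, put $\En_X(x)=\sum_{uv\in X}w_{uv}(x_u-x_v)^2$. An SDDM matrix $M$ of dimension $n$ corresponds to a connected weighted graph $G$ on $\{0,1,\dots,n\}$ with $\norm{x}_M^2=\En_G(x)$. The vertex $0$ is the \emph{ground}. We always set $x_0=0$, and we set the corresponding basis vector $e_0$ to zero. The effective resistance is $R(u,v)=\norm{e_u-e_v}^2_{M^{-1}}$.

\begin{fact}[see \cite{LP16}]\label{fact:res}
Schur complements of SDDM matrices are SDDM and preserve effective resistances. The function $R$ is a metric, $\sum_{uv\in G}w_{uv}R(u,v)=n$, and $R(u,v)\ge1/M_{uu}$ for $u\notin\{0,v\}$.
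\end{fact}

Let $\partial S$ be the set of edges leaving $S$. We use two forms of Cheeger's inequality.

\begin{fact}[see \cite{Moh89}]\label{fact:cheeger}
Let $H$ be an unweighted graph of maximum degree at most $\Delta$, and let $h>0$.
\begin{enumerate}
\item If $|\partial S|\ge h|S|$ for all $S\subseteq N$, then $\En_H(f)\ge\frac{h^2}{2\Delta}\norm{f}^2$ for all $f$ supported in $N$.
\item In polynomial time one can either find a nonempty set $S$ of at most half the vertices with $|\partial S|\le h|S|$, or conclude that the second Laplacian eigenvalue is at least $h^2/(4\Delta)$.
\end{enumerate}
\end{fact}

The next statement follows from \cite[Theorem 1.4]{MSS15} by scaling and adding deterministic vectors.

\begin{theorem}\label{thm:mss}
Let $z_1,\dots,z_n$ be independent, finitely supported random vectors with $\sum_v\E z_vz_v^T\preceq\sigma I$ and $\E\norm{z_v}^2\le\sigma$ for all $v$. Then $\sum_vz_vz_v^T\preceq4\sigma I$ with positive probability.
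\end{theorem}

We use one step of the vertex sparsifier chain as a black box. It combines Lemma 5.2, Lemma 5.6 and Theorem 8.13 of \cite{LPS15}. See also \cite[Section 3]{KLPSS16}.

\begin{theorem}\label{thm:vertex}
For every $\eta>0$ there is a $C_\eta$ with the following property. Given an SDDM matrix $M$ of dimension $n\ge C_\eta$ with $m$ nonzeros, one can find in expected time $C_\eta m$ an SDDM matrix $S$ and linear operators $Z\succeq0$ and $P$ such that
\[
Z+PS^{-1}P^T\approx_\eta M^{-1}.
\]
The matrix $S$ has dimension at most $39n/40$ and at most $C_\eta m$ nonzeros. Each of $Z$, $P$ and $P^T$ can be applied in time $C_\eta m$.
\end{theorem}

A randomized solver has \emph{error $\eps$} if, for every $b$, its output $\tilde x$ satisfies
\[
\E\norm{\tilde x-M^{-1}b}_M^2\le\eps^2\norm{M^{-1}b}_M^2 .
\]
Calling such a solver $t$ times, each time on the current residual and with fresh randomness, gives error $\eps^t$. This is iterative refinement.

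\section{Existence of Factorizations of Optimal Size and Depth}\label{sec:chol}

Throughout this section $g\ge1$ is an integer, which will be of order $1/\eps$.

\subsection{The Elimination Order}

Let $S$ be an SDDM matrix and let $d_u=S_{uu}$. Consider the random walk with transition probabilities $P(u,u')=w_{uu'}/d_u$, stopped at the ground. For a set $F$ of non-ground vertices, let $\chi(u)$ be the first vertex outside $F$ on a walk from $u$. In particular, $\chi(u)=u$ for $u\notin F$. Let $\Gamma=\sum_{t\ge0}(P_{FF})^t$. By reversibility, $d_v\Gamma(v,u)=d_u\Gamma(u,v)$.

\begin{lemma}\label{lem:subset}
If $S$ has dimension $N$, then there are a set $F$ with $|F|\ge N/10$ and labels $a:F\to\{1,\dots,g\}$ such that every $v\in F$ satisfies
\begin{enumerate}
\item[(a)] $\sum_{u\in F}P(v,u)\le1/5$,
\item[(b)] $d_v\,\E R(v,\chi(v))\le50$,
\item[(c)] $\sum_u(\Gamma(v,u)+\Gamma(u,v))\le50$, and
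\item[(d)] $\sum_{u\ne v}(\Gamma(v,u)+\Gamma(u,v))(1+|a_u-a_v|)^{-2}\le50/g$.
\end{enumerate}
Moreover, for every $x$,
\begin{equation}\label{eq:exit}
\sum_{u\in F}d_u\,\E(x_u-x_{\chi(u)})^2\le7\norm{x}_S^2 .
\end{equation}
\end{lemma}

\begin{proof}
Split the non-ground vertices into five classes so as to minimize the total weight inside classes. No vertex gains by moving, so the largest class $F'$ satisfies (a). For this set, the rows of $\Gamma$ sum to at most $5/4$.

By the triangle inequality along the walk, the left side of (b) is at most
\[
\tau_v=d_v\sum_{u}\Gamma(v,u)\sum_{u'}P(u,u')R(u,u')=\sum_u\Gamma(u,v)\sum_{u'}w_{uu'}R(u,u').
\]
Fact~\ref{fact:res} gives $\sum_v\tau_v\le5N/2$, so the average of $\tau_v$ over $F'$ is at most $25/2$. The average of the left side of (c) is at most $5/2$. For independent uniform labels, the left side of (d) has expected average at most $15/(2g)$. Fix labels that achieve this. By Markov's inequality, at least half of $F'$ satisfies $\tau_v\le50$, (c) and (d). Let $F$ be the set of these vertices. Passing from $F'$ to $F$ only decreases the entries of $\Gamma$, so (a)--(d) hold.

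For \eqref{eq:exit}, write $x_u-x_{\chi(u)}$ as the sum of the increments of the walk. For $u'\in F$, reversibility and (a) give $\sum_ud_u(P_{FF})^t(u,u')\le5^{-t}d_{u'}$. So the increment at time $t\ge0$, weighted by $d_u$ and summed over starting points $u$, has second moment at most $2\cdot5^{-t}\norm{x}_S^2$. Now apply Minkowski's inequality and note that $2(1-5^{-1/2})^{-2}<7$.
\end{proof}

Fix an SDDM matrix $M$ and let $V_1=\{1,\dots,n\}$. Let $S_i$ be the exact Schur complement of $M$ onto $V_i$. Apply Lemma~\ref{lem:subset} to $S_i$ to obtain $F_i$, its labels, and the random map $\chi_i$. Set $V_{i+1}=V_i\setminus F_i$, so that $|V_i|\le0.9^{i-1}n$. For vertices in $F_i$, the symbols $d$ and $\Gamma$ refer to $S_i$. We order the vertices by level $i$, then by label, breaking ties arbitrarily. The ground comes last.

Let $\Pi_lx$ be the vector of least $M$-norm that agrees with $x$ on $V_l$, that is, its harmonic extension. The $\Pi_l$ are a decreasing sequence of $M$-orthogonal projections, and $\norm{\Pi_lx}_M=\norm{x_{V_l}}_{S_l}$. For $u\in V_l$ we have $(\Pi_{l+1}x)_u=\E x_{\chi_l(u)}$. Given $x$, put $y_l=(\Pi_l-\Pi_{l+1})x$. This vector vanishes on $V_{l+1}$. By orthogonality and (a),
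\begin{equation}\label{eq:y}
\sum_l\norm{y_l}_M^2=\norm{x}_M^2,\qquad \sum_{u\in F_l}d_u\,y_l(u)^2\le\tfrac54\norm{y_l}_M^2 .
\end{equation}

Let $M=U_*^TU_*$ be the exact Cholesky factorization in our order. For $v\in F_i$, row $v$ of $U_*$ is $\sqrt{D_v}\,\rho_v^T$, where $D_v\le d_v$ is the pivot and $\rho_v=e_v-\sum_{u>v}p_{vu}e_u$. The sum $\sum_up_{vu}x_u$ is the value at $v$ of the harmonic extension from the later vertices. Thus $p_{vu}$ is the probability that $u$ is the first vertex later than $v$ on the walk from $v$ in $S_i$. It follows that
\begin{equation}\label{eq:rho}
\rho_v^T\Pi_{i+1}=0,\qquad p_{vu}\le\Gamma(v,u)\quad\text{for }u\in F_i .
\end{equation}

\subsection{Sampling the Rows}

We represent a row by a nonnegative measure $\nu$ on ordered pairs of distinct vertices, and define
\[
[\nu]=\sum\nu(u,u')(e_u-e_{u'}),\quad \En_\nu(x)=\sum\nu(u,u')(x_u-x_{u'})^2,\quad R(\nu)=\sum\nu(u,u')R(u,u').
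\]
Suppose that $\nu$ lives on $V_l\cup\{0\}$. To \emph{push $\nu$ through level $l$}, replace each pair $(u,u')$ by the law of $(\chi_l(u),\chi_l(u'))$, using independent walks, and discard pairs with equal entries. Pushing through levels $l,\dots,k-1$ in turn changes $[\nu]$ to $\Pi_k^T[\nu]$.

\begin{lemma}\label{lem:push}
Let $\nu'$ be the push of $\nu$ through level $l$. Then $R(\nu')\le101R(\nu)$. If $\En_\nu(x)\le\sigma\norm{x}_M^2$ for all $x$, then $\En_{\nu'}(x)\le24\sigma\norm{x}_M^2$ for all $x$.
\end{lemma}

\begin{proof}
For $u\in F_l$ and any other $u'\in V_l\cup\{0\}$, (b) and Fact~\ref{fact:res} give $\E R(u,\chi_l(u))\le50R(u,u')$. The first claim follows from the triangle inequality. For the second, the choice $x=\Pi_le_u$ shows that the pairs containing $u\in F_l$ have mass at most $\sigma d_u$. Hence
\[
\En_{\nu'}(x)\le3\En_\nu(x)+3\sigma\sum_{u\in F_l}d_u\E(x_u-x_{\chi_l(u)})^2,
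\]
and \eqref{eq:exit} finishes the proof.
\end{proof}

Let $U$ be the random matrix whose rows are generated independently as in Figure~\ref{fig:row}. It is upper triangular with positive diagonal.

\begin{figure}[ht]
\begin{algbox}
$\textsc{SampleRow}(v)$, where $v\in F_i$.
\begin{enumerate}
\item For each $r\ge1$, let $p_r$ be the sum of $p_{vu}$ over $u\in F_i$ with $a_u=a_v+r$, and let $\theta_r=\min(g^2,gr^2)$. Draw $\lceil\theta_rp_r\rceil$ such vertices independently, with probabilities $p_{vu}/p_r$, and divide the mass $p_r$ equally among the draws. Let $\tilde p_{vu}$ be the mass that $u$ receives.
\item Sample the exits $\chi_i(\cdot)$. Let $\nu_0$ give mass $1$ to $(v,\chi_i(v))$ and mass $\tilde p_{vu}$ to each $(\chi_i(u),u)$.
\item For $j=1,\dots,J_i$, where $J_i=\lceil2\log_2(i+1)\rceil$:
\begin{enumerate}
\item Let $\bar\nu_j$ be the push of $\nu_{j-1}$ through levels $i,\dots,i+j-1$, and let $c_j$ be its mass.
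\item Draw $q_j=1000^jg^2$ independent pairs from $\bar\nu_j/c_j$, or none if $c_j=0$. Form $\nu_j$ by adding the reverse of each of them to $\nu_{j-1}$ with mass $c_j/q_j$.
\end{enumerate}
\item Return $\sqrt{D_v}\,[\nu_{J_i}]^T$.
\end{enumerate}
\end{algbox}
\caption{Sampling one row of the factor.}\label{fig:row}
\end{figure}

\begin{lemma}\label{lem:moments}
Let $z_v^T$ be row $v$ of $U-U_*$. Then $\sum_v\E z_vz_v^T\preceq O(g^{-2})M$, and $\E\norm{z_v}_{M^{-1}}^2=O(g^{-2})$ for every $v$.
\end{lemma}

\begin{proof}
Fix $x$ and $v\in F_i$, and let $J=J_i$. Put $h_j=y_{i+j}$ for $0\le j<J$, and $h_J=\Pi_{i+J}x$. The vector $z_v$ is supported on $V_i$. For $j<J$, the pairs added after $\nu_j$ lie in $V_{i+j+1}\cup\{0\}$, where $h_j$ vanishes. Therefore
\[
z_v^Tx=\sqrt{D_v}\sum_{j=0}^J\xi_j,\qquad \xi_j=([\nu_j]-\rho_v)^Th_j .
\]
For $j\ge1$ we have $\rho_v^Th_j=0$ and $[\nu_{j-1}]^Th_j=[\bar\nu_j]^Th_j$. So $\xi_j$ is exactly the sampling error of round $j$. Given the earlier rounds, it has mean zero and variance at most $(c_j/q_j)\En_{\bar\nu_j}(h_j)$. In particular,
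\begin{equation}\label{eq:orth}
\E(z_v^Tx)^2\le d_v\sum_j\E\xi_j^2 .
\end{equation}

We first bound $\xi_0=\sum_{u\in F_i,\,u>v}(p_{vu}-\tilde p_{vu})y_i(u)$. Its mean comes from the vertices with $a_u=a_v$, and their $p_{vu}$ sum to at most $50/g$ by \eqref{eq:rho} and (d). By Cauchy--Schwarz, the squared mean is at most $(50/g)\sum_{a_u=a_v}p_{vu}y_i(u)^2$. The variance is at most $\sum_{a_u>a_v}p_{vu}y_i(u)^2/\theta_{a_u-a_v}$. Since $d_vp_{vu}\le d_u\Gamma(u,v)$,
\begin{equation}\label{eq:xi0}
d_v\E\xi_0^2\le50\sum_{u\in F_i\setminus\{v\}}\kappa_{uv}\,d_uy_i(u)^2,\qquad
\kappa_{uv}=\Gamma(u,v)\Big(\frac1{g^2}+\frac1{g(1+|a_u-a_v|)^2}\Big).
\end{equation}
By (c) and (d), the off-diagonal row and column sums of $\kappa$ are $O(g^{-2})$.

Now let $j\ge1$, and ignore the orientation of pairs. The mass of $\nu_0$ is at most $2$, and it at most doubles in each round, so $c_j\le2^j$. Let $\mu_{v,j}$ be the push of $d_v\E\nu_0$ through levels $i,\dots,i+j-1$. The measure added in round $j$ has conditional expectation $\bar\nu_j$. By induction, $d_v\E\bar\nu_j=2^{j-1}\mu_{v,j}$, and hence
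\begin{equation}\label{eq:xij}
d_v\E\xi_j^2\le250^{-j}g^{-2}\,\En_{\mu_{v,j}}(h_j).
\end{equation}
The measure $d_v\E\nu_0$ is at most $\sum_u\Gamma(u,v)\,d_u\,\mathrm{law}(u,\chi_i(u))$. So (b), (c), \eqref{eq:exit} and Lemma~\ref{lem:push} give
\[
\sum_{v\in F_i}\En_{\mu_{v,j}}(h_j)\le O(24^j)\norm{h_j}_M^2,\qquad R(\mu_{v,j})=O(101^j).
\]

Summing \eqref{eq:orth} over all $v$ and using \eqref{eq:y} yields the first claim:
\[
\sum_v\E(z_v^Tx)^2\le O(g^{-2})\sum_i\Big(\sum_{j\ge0}2^{-j}\norm{y_{i+j}}_M^2+2^{-J_i}\norm{x}_M^2\Big)=O(g^{-2})\norm{x}_M^2 .
\]
For the second claim, fix $v$ and sum \eqref{eq:orth} over $x$ in an $M$-orthonormal basis. The left side becomes $\E\norm{z_v}_{M^{-1}}^2$. In \eqref{eq:xi0}, the terms $d_uy_i(u)^2$ sum to the squared norm of the functional $x\mapsto\sqrt{d_u}\,y_i(u)$. This is at most $5/4$ by \eqref{eq:y}. In \eqref{eq:xij}, the terms $\En_{\mu_{v,j}}(h_j)$ sum to at most $R(\mu_{v,j})$, because $h_j$ is an $M$-orthogonal projection of $x$. The total is $O(g^{-2})$.
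\end{proof}

\begin{lemma}\label{lem:depth}
Let $n\ge2$. Every outcome $U$ has $O(g^2n)$ nonzeros. Substitution with $U$ or $U^T$ can be performed with $O(g^2n)$ work in depth $O(g\log n)$.
\end{lemma}

\begin{proof}
The measure $\nu_j$ has $O(1000^jg^2)$ pairs. So a row at level $i$ has $O((i+1)^{20}g^2)$ nonzeros, and the size bound follows from $|F_i|\le0.9^{i-1}n$.

Draw an arc from $v$ to $u\ne v$ when $U_{vu}\ne0$. Give $v\in F_i$ the rank $2gi+a_v$. Ranks are at most $h=O(g\log n)$, and they increase along arcs. We claim that, for an absolute constant $A$, at most $A^r$ arcs out of $v$ increase the rank by exactly $r$. Within level $i$ there are at most $\theta_rp_r+1=O(r^4)$ such arcs, since $p_r\le50(1+r)^2/g$ by (d). Arcs into level $i+j$, for $j\ge1$, have $r\ge gj$. They come from pairs of $\nu_{\min(j,J_i)}$, so there are $O(1000^jg^2)$ of them. This proves the claim. An integer $L$ has at most $2^L$ compositions, so the number of directed paths is at most $n\sum_{L\le h}(2A)^L=2^{O(h)}$.

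Let $N_v=1+\sum_{v\to u}N_u$ be the number of paths starting at $v$. Substitution computes $x_v$ as a linear combination of $b_v$ and the $x_u$ with $v\to u$. By Kraft's inequality, the additions can be arranged in a binary tree in which $x_u$ has depth at most $\lceil\log_2(N_v/N_u)\rceil$ and $b_v$ has depth at most $\lceil\log_2N_v\rceil$. The logarithms telescope along every path, so the depth is $O(h)+\log_2\max_vN_v=O(h)$. For $U^T$, reverse the arcs.
\end{proof}

\begin{theorem}\label{thm:chol}
Let $M$ be an SDDM matrix of dimension $n\ge2$, and let $0<\eps\le1$. For some ordering of the indices there is an upper triangular matrix $U$ with $O(n/\eps^2)$ nonzeros such that
\[
U^TU\approx_\eps M .
\]
Systems in $U$ and $U^T$ can be solved by substitution with $O(n/\eps^2)$ work in depth $O(\eps^{-1}\log n)$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:mss} to the vectors $M^{-1/2}z_v$ of Lemma~\ref{lem:moments}. Some outcome has $\norm{(U-U_*)M^{-1/2}}=O(1/g)$. As $U_*M^{-1/2}$ is orthogonal, all singular values of $UM^{-1/2}$ are $1\pm O(1/g)$. Take $g=\lceil C/\eps\rceil$ for a large constant $C$ and apply Lemma~\ref{lem:depth}.
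\end{proof}

\subsection{Matching Lower Bounds}

\begin{proposition}\label{prop:lower}
Let $n^{-1/2}\le\eps\le1/16$. There are SDDM matrices $M_1$ and $M_2$ of dimension $n$ such that, for every ordering and every upper triangular $U$:
\begin{enumerate}
\item if $U^TU\approx_\eps M_1$, then $U$ has $\Omega(n/\eps^2)$ nonzeros;
\item if $U^TU\approx_\eps M_2$, then the arcs of $U$ contain a path of length $\Omega(\eps^{-1}\log n)$, so substitution needs that depth.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $J$ denote an all-ones matrix, and let $d=\lfloor1/(64\eps^2)\rfloor$. Let $M_1$ consist of $\lfloor n/d\rfloor$ diagonal blocks $I-J/(2d)$ of size $d$, padded by an identity. The Schur complement of a block onto $N$ indices is $I-J/(d+N)$. So, in any order, the exact factor $U_*$ has at least $nd/8$ entries of absolute value at least $1/(2d)$.

We may assume that $U$ has positive diagonal. The matrix $Y=UU_*^{-1}$ is then triangular with positive diagonal, so $\operatorname{tr}Y\ge n+\ln\det Y$. Its squared singular values are $e^{t_k}$ with $|t_k|\le\eps$. Since $\norm{U_*}\le1$,
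\[
\norm{U-U_*}_F^2\le\norm{Y-I}_F^2\le\sum_k(e^{t_k}-1-t_k)\le n\eps^2 .
\]
Thus $U$ vanishes at no more than $4d^2n\eps^2\le nd/16$ of those entries.

Let $M_2=(n+1)I-J$. Group the indices into layers by the length of the longest path ending at them, and reorder by layer. This keeps $U$ triangular. Let $A$ be a layer, and let $N$ count the indices in it and in later layers. The Schur complement of $U^TU$ onto these $N$ indices has a diagonal $A\times A$ block. That block is an $\eps$-approximation of $B=(n+1)(I-J/(N+1))$, the corresponding block for $M_2$. Hence $\one^TB\one\ge e^{-2\eps}\operatorname{tr}B$, which gives $|A|\le1+2\eps N$. As long as $N\ge\sqrt n$, each layer therefore removes at most a $3\eps$ fraction of the remaining indices.
\end{proof}

For constant $\eps$, depth $\Omega(\log n)$ is necessary for any circuit. A constant-factor approximation of $M_2^{-1}$ has entries $O(1/n)$ that sum to $\Omega(n)$, so one of its rows has $\Omega(n)$ nonzeros.

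\section{Resistance Clustering in Linear Time}\label{sec:cluster}

We now begin the construction of the solver. Graphs in this section are unweighted, and $\cut_H(\PP)$ is the number of edges of $H$ between different parts of a partition $\PP$.

We need two subroutines. The first makes all small sets expand, at a cost per vertex that does not depend on $n$. Its proof is in Appendix~\ref{app:trim}.

\begin{lemma}\label{lem:trim}
Let $H$ have $n$ vertices and maximum degree at most $\Delta$, where $2\le\theta\le\Delta\le\sigma$. A deterministic procedure $\textsc{Trim}(H,\Delta,\theta,\sigma)$ runs in time $n\sigma^{O(1)}$ and deletes at most $\theta n$ edges. The remaining graph $H'$ satisfies
\[
\En_{H'}(f)\ge\lambda\norm{f}^2,\qquad \lambda=\Omega\big(\theta^4/(\Delta^3\log^2\sigma)\big),
\]
whenever the support of $f$ has at most $\sigma$ vertices and contains at most half of each component of $H'$.
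\end{lemma}

The second subroutine lowers the degree. The procedure $\textsc{Sample}(G,p,d)$ keeps each edge of $G$ independently with probability $p$. It then deletes all edges at vertices whose degree exceeds $4d$.

\begin{lemma}\label{lem:sample}
Let $G$ have $n$ vertices and maximum degree at most $d/p$, where $d\ge1$, and let $H=\textsc{Sample}(G,p,d)$. Every random partition $\PP$, even one that depends on $H$, satisfies
\[
\E\,\cut_G(\PP)\le(2/p)\big(\E\,\cut_H(\PP)+3n\big).
\]
\end{lemma}

\begin{proof}
Let $H^0$ be the sample before the deletions, and let $Z_S=\frac p2|\partial_GS|-|\partial_{H^0}S|$. Since $1-1/e\ge1/2$, we have $\E e^{Z_S}\le1$. By Jensen's inequality, $Z=\max_SZ_S$ has $\E Z\le n\ln2$. Averaging $Z_S\le Z$ over all unions $S$ of parts gives $\frac p2\cut_G(\PP)\le\cut_{H^0}(\PP)+2Z$.

A sampled edge is deleted on account of an endpoint only if at least $3d$ other edges are sampled there. By a Chernoff bound this has probability at most $e^{(e-1)d-3d}\le e^{-d}$. So at most $nde^{-d}\le n$ edges are deleted in expectation.
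\end{proof}

Let $\Delta$ be a sufficiently large integer. For $j\ge0$ set
\[
\theta=\Delta^{0.9},\quad \Delta_j=\Delta^{j+1},\quad r_j=\Delta_j^6,\quad t_j=\Delta^{30j^2},\quad k_j=t_{j+1},\quad \sigma_j=2k_j^2 .
\]
Let $\lambda_j$ be the bound that Lemma~\ref{lem:trim} gives for $(\Delta_j,\theta,\sigma_j)$. Since $\Delta$ is large, $\lambda_0\ge\Delta^{0.55}$ and $\lambda_j\ge\Delta_j^{-4}$. At level $j$, a component is \emph{large} if it has at least $2\sigma_j$ vertices, and \emph{small} otherwise. The algorithm appears in Figure~\ref{fig:cluster}. It terminates because $\sigma_j$ tends to infinity while the number $n_j$ of vertices of $H_j$ never grows.

\begin{figure}[ht]
\begin{algbox}
$\PP_j=\textsc{Cluster}(H_j,j)$, where $H_j$ has maximum degree at most $\Delta_j$.
\begin{enumerate}
\item Let $H'=\textsc{Trim}(H_j,\Delta_j,\theta,\sigma_j)$. If all its components are small, return them.
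\item Mark each vertex of the large components independently with probability $1/k_j$. Grow a breadth-first forest in $H'$ from the marked vertices to depth $r_j$. Each unreached vertex of a large component forms a tree by itself.
\item Cut the preorder of each tree into consecutive \emph{cells} of $k_j$ vertices, the last possibly smaller. Let $G$ be obtained from the large components of $H'$ by merging each cell into its first vertex.
\item Let $H_{j+1}=\textsc{Sample}(G,36/k_j,36\Delta_j)$ and $\PP_{j+1}=\textsc{Cluster}(H_{j+1},j+1)$.
\item Delete from $H'$ the edges between cells in different parts of $\PP_{j+1}$. Apply \textsc{Trim} again, with the same parameters, to obtain $H''$.
\item Return as parts the small components of $H''$ and, for each $A\in\PP_{j+1}$, the union of the large components of $H''$ that lie in the cells of $A$.
\end{enumerate}
\end{algbox}
\caption{Partitioning into sets of small resistance diameter.}\label{fig:cluster}
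\end{figure}

\begin{theorem}\label{thm:cluster}
There is a constant $a\ge1$ such that the following holds for all sufficiently large $\Delta$. If $H$ has $n$ vertices and maximum degree at most $\Delta$, then $\textsc{Cluster}(H,0)$ runs in expected time $O(n\Delta^a)$ and returns a partition $\PP$ with $\E\,\cut_H(\PP)\le3\Delta^{0.9}n$. For every outcome, all $u,v$ in the same part, and all $x$,
\[
(x_u-x_v)^2\le\Delta^{-1/2}\,\En_H(x).
\]
\end{theorem}

\begin{proof}
\emph{Time.} In a large component of $H'$, every set $S$ of at most $\sigma_j$ vertices has $|\partial S|\ge\lambda_j|S|$. So a ball grows by a factor of at least $1+\Delta_j^{-5}$ per step until it has more than $\sigma_j$ vertices. This takes at most $r_j$ steps. A vertex is therefore unreached in Step 2 with probability at most $(1-1/k_j)^{\sigma_j}\le1/k_j$. The expected number of trees is at most $2n_j/k_j$, and hence
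\[
\E[n_{j+1}\mid H_j]\le3n_j/k_j .
\]
Thus $\E n_j\le3^j\Delta^{-10j^3}n$. Level $j$ takes time $n_j\Delta^{O((j+1)^2)}$, and the sum over $j$ has expectation $n\Delta^{O(1)}$.

\emph{Cut edges.} We show by backward induction that $\E[\cut_{H_j}(\PP_j)\mid H_j]\le3\theta n_j$. Only deleted edges are cut, and the calls to \textsc{Trim} delete at most $2\theta n_j$. The graph $G$ has degree at most $k_j\Delta_j$, and $H_{j+1}$ has degree at most $144\Delta_j\le\Delta_{j+1}$. By Lemma~\ref{lem:sample} and induction, the expected number of other deletions is at most
\[
\frac{2k_j}{36}\,(3\theta+3)\,\frac{3n_j}{k_j}\le\theta n_j .
\]

\emph{Resistance.} Fix $x$. The vertex sets of the $H_j$ are nested, so we may put $\En_j=\En_{H_j}(x)$. For a cell $c$ of level $j$, let $\omega_c$ be the largest difference of $x$ on $c$. Two vertices of a cell are joined by a tree path of at most $2r_j$ edges. A subtree is an interval of the preorder, so each tree edge lies on such paths for at most two cells. By Cauchy--Schwarz,
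\begin{equation}\label{eq:cells}
\sum_c\omega_c^2\le4r_j\En_j .
\end{equation}
Hence $\En_{j+1}\le3\En_j+3\Delta_{j+1}\sum_c\omega_c^2\le\Delta_j^9\En_j$, and so $\En_j\le\Delta^{9j^2}\En_0$. Define
\[
\gamma_j=\sqrt{\En_j/(\lambda_jt_j)},\qquad \gamma_j'=\sqrt{4r_j\En_j/t_{j+1}} .
\]
Then $\gamma_0^2\le\Delta^{-0.55}\En_0$. For $j\ge1$, both $\gamma_j^2$ and $(\gamma'_{j-1})^2$ are at most $\Delta^{-13j^2}\En_0$. So $\sum_j(\gamma_j+\gamma_j')\le2\Delta^{-0.275}\sqrt{\En_0}$.

Let $A_0$ be a part of $\PP_0$. Unless it is a small component, it comes from a part $A_1$ of $\PP_1$. Continue in this way until reaching a part $A_J$ that is a small component. Let $\mu$ be a median of $x$ on $A_J$, and put $\mu_j=\mu+\sum_{i=j}^J(\gamma_i+\gamma_i')$. We claim that fewer than $t_j$ vertices of $A_j$ have $x_v>\mu_j$.

We prove this by backward induction. Let $f=\max(x-\mu_j+\gamma_j,0)$ on $A_j$, and $f=0$ elsewhere. If $j=J$, the support of $f$ contains at most half of a small component. If $j<J$, each vertex of the support lies in a cell $c$ whose first vertex has value above $\mu_{j+1}$, or which has $\omega_c>\gamma_j'$. By induction and \eqref{eq:cells}, $A_{j+1}$ has at most $2t_{j+1}$ such cells. So the support has at most $\sigma_j$ vertices, all in large components.

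In both cases Lemma~\ref{lem:trim} applies to $f$ in the last trimmed graph of level $j$. As $A_j$ is a union of components of that graph, the energy of $f$ there is at most $\En_j$. Thus $\norm{f}^2\le\En_j/\lambda_j=t_j\gamma_j^2$, and fewer than $t_j$ vertices have $f>\gamma_j$. This proves the claim.

Since $t_0=1$, we get $x\le\mu_0$ on all of $A_0$. The same argument applies to $-x$. So $|x_u-x_v|\le4\Delta^{-0.275}\sqrt{\En_0}$ for $u,v\in A_0$, which suffices for large $\Delta$.
\end{proof}

\section{Cores of Weighted Graphs}\label{sec:cores}

Let $G$ be the graph of an SDDM matrix $M$ of dimension $n$. From now on $m$ is its number of edges. We construct a sequence of contractions of $G$. For each we find a \emph{core}: a small set of edges, relative to which every other edge has a small product of weight and resistance.

\subsection{Contracting a Maximum Spanning Tree}

Compute a maximum weight spanning tree $T$ in expected time $O(m)$ \cite{KKT95}. We define edge sets $T=T_0\supset T_1\supset\dots\supset T_d=\emptyset$. A \emph{node} of level $s$ is a component of $T\setminus T_s$, so that $T_s$ is a tree on the nodes. Let $n_s=|T_s|$, which is the number of nodes that do not contain the ground. For $s<d$ put
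\[
K_s=m/n_s .
\]

At least half of those $n_s$ nodes contain at most $4K_s$ ends of edges of $G$. By two-coloring the tree $T_s$, choose a set $I_s$ of at least $n_s/4$ of them, no two adjacent in $T_s$. Merge each node of $I_s$ into its neighbor across its heaviest edge of $T_s$. Let $T_{s+1}$ consist of the edges not used for these merges. Then $K_{s+1}\ge\frac43K_s$, and the whole sequence takes time $O(n)$ once the degrees are known. We will often use that $\sum_{t\ge s}K_t^{-c}=O(K_s^{-c})$ for each fixed $c>0$.

Let $W_s$ be the space of vectors that are constant on the nodes of level $s$, and thus zero on the node of the ground. Define $Q_s:W_s\to W_{s+1}$ by giving each node of $I_s$ the value of the node into which it is merged.

\begin{lemma}\label{lem:Q}
For $z\in W_s$, we have $\norm{z-Q_sz}_M^2\le8K_s\,\En_{T_s}(z)$.
\end{lemma}

\begin{proof}
The vector $z-Q_sz$ vanishes outside the nodes of $I_s$. On a node $v\in I_s$ it equals the difference $\delta_v$ of $z$ across the chosen edge $f_v$. Since $T$ is a maximum spanning tree, none of the at most $4K_s$ edges of $G$ that leave $v$ is heavier than $f_v$. So $\norm{z-Q_sz}_M^2\le2\sum_v4K_sw_{f_v}\delta_v^2$. The edges $f_v$ are distinct.
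\end{proof}

\subsection{Finding All the Cores at Once}

\begin{lemma}\label{lem:cores}
There is a constant $\gamma\in(0,1)$ with the following property. If $K_0$ exceeds a sufficiently large constant, then in expected time $O(m)$ one can list edge sets $X_s\supseteq T_s$, for all $s<d$, with $\E|X_s|=O(mK_s^{-\gamma})$. For every outcome, every edge $uv\notin X_s$ and every $z\in W_s$,
\[
w_{uv}(z_u-z_v)^2\le K_s^{-2\gamma}\,\En_{X_s}(z).
\]
\end{lemma}

\begin{proof}
\emph{Removing the weights.} Let the length $\ell_e$ of an edge be the power of two with $\ell_e^{-2}\le w_e<4\ell_e^{-2}$. Every edge $f$ on the path in $T$ between the ends of $e$ has $\ell_f\le\ell_e$. For each length $\ell$, take the union of the tree paths of the edges of length $\ell$, and call its components \emph{pieces} of length $\ell$. For each piece, list the ends of its edges of length $\ell$ in the preorder of $T$. Concatenate these lists to number all ends of edges $1,\dots,2m$.

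This takes expected time $O(m)$. Hashing the lengths and traversing $T$ once lists the ends of each length in preorder. With constant time lowest common ancestors \cite{HT84}, we build the compressed subtree on each list in time linear in the list. Subtree sums then show which of its edges are covered by the paths.

If the ends $i$ and $i+1$ belong to the same piece of length $\ell$, put $c_{if}=\ell_f/\ell$ for each edge $f$ on the tree path between them. All other $c_{if}$ are zero. For each $\ell\ge\ell_f$, the edge $f$ is in at most one piece, and it is on at most two of these paths. Therefore
\begin{equation}\label{eq:col}
\sum_ic_{if}\le4 .
\end{equation}

Given $z$, put $\zeta_e=|z_u-z_v|/\ell_e$ for each edge $e=uv$. If the end $i$ lies at the vertex $u$ and belongs to a piece of length $\ell$, let $y_i$ be $z_u/\ell$ plus a constant depending on the piece. Choose the constants so that $y_i=y_{i+1}$ wherever two lists meet. Both ends of an edge belong to the same piece. So
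\begin{equation}\label{eq:line}
|y_i-y_{i'}|=\zeta_e\ \text{ if $i,i'$ are the ends of $e$},\qquad |y_i-y_{i+1}|\le\sum_fc_{if}\zeta_f\ \text{ for all $i<2m$}.
\end{equation}

\emph{Blocks.} Let $D_s$ be the largest power of two not exceeding $K_s^{1/4}$. Cut the list into consecutive \emph{blocks} of $D_s$ ends, the last possibly smaller. Blocks of successive levels are nested. For $f\in T$ let $\phi_f=\sum_{s:f\in T_s}D_s^3$. Then $\sum_f\phi_f=\sum_sn_sD_s^3=O(m)$. Let $\psi_i=\sum_fc_{if}\phi_f$. This is a scaled tree distance, so it takes constant time to compute. By \eqref{eq:col}, $\sum_i\psi_i=O(m)$.

Call a block $B$ of level $s$ \emph{good} if $\sum_{i\in B}\psi_i\le D_s^2$. Prefix sums identify the good blocks. The other blocks contain $O(m/D_s)$ ends in total. A good block has $\sum_{i\in B}\sum_{f\in T_s}c_{if}\le1/D_s$. Now let $z\in W_s$, so that $\zeta_f=0$ for $f\in T\setminus T_s$. Let $\omega_B$ be the largest difference of $y$ on $B$. By \eqref{eq:line}, Cauchy--Schwarz and \eqref{eq:col},
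\begin{equation}\label{eq:blocks}
\sum_{B\text{ good}}\omega_B^2\le\frac1{D_s}\sum_{i,f}c_{if}\zeta_f^2\le\frac4{D_s}\En_{T_s}(z).
\end{equation}

\emph{Clustering.} Let $G_s$ be the unweighted graph on the good blocks of level $s$ formed by the edges with both ends in good blocks. It has $O(m/D_s)$ vertices and degree at most $D_s$. With $a$ as in Theorem~\ref{thm:cluster}, set
\[
\gamma=\frac1{80a},\qquad \Lambda_s=4\lceil D_s^{1/(2a)}\rceil=\Theta(K_s^{10\gamma}),\qquad p_s=\frac{\Lambda_s}{4D_s}.
\]
Compute $H_s=\textsc{Sample}(G_s,p_s,\Lambda_s/4)$, and partition it by Theorem~\ref{thm:cluster} with $\Delta=\Lambda_s$. We do not build $G_s$. We sample from the edge array of $G$ by skipping geometrically distributed gaps, in expected time $O(\log K_s)$ per sampled edge, and drop edges that are not in $G_s$. Level $s$ takes expected time $O(mD_s^{-1/2}\log K_s)$, and these times sum to $O(m)$.

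An edge \emph{passes at level $s$} if its ends lie in good blocks of the same part, possibly in the same block. Otherwise it \emph{fails}. By Lemma~\ref{lem:sample}, the expected number of edges failing at level $s$ is
\[
O(m/D_s)+O\big(p_s^{-1}\Lambda_s^{0.9}\,m/D_s\big)=O(mK_s^{-\gamma}).
\]
Let $Y_s$ be the set of edges that fail at some level $t\ge s$. Let $X_s$ consist of $T_s$, $Y_s$ and the edges of $H_s$, all with their weights in $G$. Then $\E|X_s|=O(mK_s^{-\gamma})$.

For $z\in W_s$, let $\bar y$ assign to each good block the value of $y$ at its first end. By \eqref{eq:line} and \eqref{eq:blocks},
\[
\En_{H_s}(\bar y)\le3\sum_{e\in H_s}\zeta_e^2+3D_s\sum_{B\text{ good}}\omega_B^2\le15\,\En_{X_s}(z).
\]
An edge $e=uv\notin X_s$ passes at level $s$. So Theorem~\ref{thm:cluster} and \eqref{eq:blocks} give
\[
w_e(z_u-z_v)^2\le4\zeta_e^2\le12\big(15\Lambda_s^{-1/2}+8/D_s\big)\En_{X_s}(z)=O(K_s^{-5\gamma})\,\En_{X_s}(z).
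\]
For large $K_0$ this implies the stated bound.

\emph{Listing the sets $Y_s$.} We cannot afford to test every edge at every level. Instead we label the blocks, starting at level $d-1$, where a good block is labeled by its part. A block of level $s<d-1$ receives a label if it is good and the block of level $s+1$ containing it has a label. Its label is the pair formed by its own part and that label, renamed to a small integer by radix sort. This takes time $O(m/D_s)$ at level $s$. An edge lies outside $Y_s$ exactly when its two blocks of level $s$ have labels and these agree. So we find $Y_0$ by scanning all edges, and $Y_{s+1}$ by scanning $Y_s$. The expected total time is $O(m)$.
\end{proof}

\section{A Linear Time Solver}\label{sec:solver}

\subsection{Reducing the Number of Edges}

We first analyze an exact solve in a sampled graph, restricted to an affine subspace.

\begin{lemma}\label{lem:precon}
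Let $M=X+\sum_ea_ea_e^T$, where $X\succeq0$ is positive definite on a subspace $W$. Suppose that $(a_e^Tz)^2\le p^2\norm{z}_X^2$ for all $e$ and all $z\in W$, where $0<p\le1$. Let $H=X+\sum_e\eta_ea_ea_e^T$, where the $\eta_e$ are independent and equal $1/p$ with probability $p$ and $0$ otherwise. Let $x$ minimize $\frac12\norm{x}_M^2-b^Tx$, and let $v$ minimize $\frac12\norm{v}_H^2-b^Tv$, over the same translate of $W$. Then
\[
\E\norm{v-x}_H^2\le p\norm{x}_M^2,\qquad \E\norm{v-x}_M^2\le10p\norm{x}_M^2 .
\]
\end{lemma}

\begin{proof}
Let $z=v-x\in W$. The optimality conditions give $\norm{z}_H^2=z^T(M-H)x$. Let $\norm{\cdot}_*$ be the Euclidean seminorm dual to $\norm{\cdot}_X$ on $W$, so that $\norm{a_e}_*\le p$. Since $X\preceq H$,
\[
\norm{z}_H\le\Big\|\sum_e(1-\eta_e)(a_e^Tx)a_e\Big\|_* .
\]
The terms are independent with mean zero, and $\eta_e$ has variance at most $1/p$. This proves the first bound.

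Fix $e$ and all $\eta_f$ with $f\ne e$. Let $v^+$ and $v^-$ be the minimizers with $e$ present and absent, and let $H^-$ be the matrix with $e$ absent. Let $h\in W$ satisfy $y^TH^-h=a_e^Ty$ for all $y\in W$. Then $0\le a_e^Th\le p^2$ and $v^--v^+=p^{-1}(a_e^Tv^+)h$. Hence $|a_e^T(v^--v^+)|\le p|a_e^Tv^+|$. For either value of $\eta_e$, it follows that
\[
|a_e^Tz|\le2|a_e^T(v^+-x)|+p|a_e^Tx| .
\]
We also have $\E(a_e^T(v^+-x))^2=\E[\eta_e(a_e^Tz)^2]$. Squaring, summing over $e$ and adding $\E\norm{z}_X^2$ gives $\E\norm{z}_M^2\le8\E\norm{z}_H^2+2p^2\norm{x}_M^2$, which proves the second bound.
\end{proof}

A recursive call controls its own error only in the $H$-norm. This says little about the $M$-norm, but it does control the differences across tree edges. By Lemma~\ref{lem:Q}, that is enough for one round of contraction. The resulting procedure is in Figure~\ref{fig:freeze}.

\begin{figure}[ht]
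\begin{algbox}
$\tilde x=\textsc{Freeze}(M,b)$
\begin{enumerate}
\item Compute the contractions and the cores $X_s$ of Section~\ref{sec:cores}. Set $o_0=0$.
\item For $s=0,\dots,d-1$:
\begin{enumerate}
\item Keep the edges of $X_s$. Keep every other edge independently with probability $K_s^{-\gamma}$, and multiply its weight by $K_s^\gamma$. Let $M_s$ be the matrix of this graph.
\item Let $v_s$ minimize $\frac12\norm{v}_{M_s}^2-b^Tv$ over $o_s+W_s$. The vector $v_s-o_s$ solves an SDDM system on the nodes of level $s$. Solve that system with error $K_s^{-s-1}$ to obtain $\tilde y_s\in W_s$.
\item Set $o_{s+1}=o_s+\tilde y_s-Q_s\tilde y_s$.
\end{enumerate}
\item Return $o_d$.
\end{enumerate}
\end{algbox}
\caption{Solving a dense system through a sequence of sparse ones.}\label{fig:freeze}
\end{figure}

\begin{lemma}\label{lem:freeze}
Suppose that $m/n$ exceeds a sufficiently large constant, and that Step 2(b) uses iterative refinement with a solver of error $1/2$. Then \textsc{Freeze} has error $1/2$. For each $s$ it makes $O(\log^2K_s)$ calls to that solver, on a system of dimension at most $n$ with $O(mK_s^{-\gamma})$ edges in expectation. The rest of its work takes expected time $O(m)$.
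\end{lemma}

\begin{proof}
Let $x_s$ minimize $\frac12\norm{x}_M^2-b^Tx$ over $o_s+W_s$. Then $x_0=M^{-1}b$, and $x_d=o_d$ because $W_d=\{0\}$. The affine spaces are nested, so $x_{s+1}$ is the point of $o_{s+1}+W_{s+1}$ closest to $x_s$ in the $M$-norm.

Let $\delta_s=o_s+\tilde y_s-v_s\in W_s$ be the error made in Step 2(b). The point $v_s+\delta_s-Q_s\delta_s$ lies in $o_{s+1}+W_{s+1}$. As $T_s\subseteq X_s$, Lemma~\ref{lem:Q} gives
\begin{equation}\label{eq:step}
\norm{x_{s+1}-x_s}_M\le\norm{v_s-x_s}_M+\sqrt{8K_s}\,\norm{\delta_s}_{M_s}.
\end{equation}

To bound $\delta_s$ we need the size of the solution that Step 2(b) approximates. Give each node a representative vertex: a node keeps its representative when nodes of $I_s$ are merged into it. By induction, $o_s$ vanishes at the representatives of level $s$. So $x_s-o_s$ is the vector in $W_s$ that agrees with $x_s$ at them, namely $Q_{s-1}\cdots Q_0x_s$. By Lemma~\ref{lem:Q},
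\[
\norm{x_s-o_s}_M\le\prod_{t<s}(1+\sqrt{8K_t})\,\norm{x_s}_M\le K_s^s\norm{x_s}_M .
\]

Condition on the cores and on the rounds before $s$. Lemma~\ref{lem:precon} applies with $p=K_s^{-\gamma}$, and $\E M_s=M$. Therefore
\[
\E\norm{v_s-o_s}_{M_s}^2\le2\E\norm{v_s-x_s}_{M_s}^2+2\norm{x_s-o_s}_M^2\le4K_s^{2s}\norm{x_s}_M^2 ,
\]
and so $\E\norm{\delta_s}_{M_s}^2\le4K_s^{-2}\norm{x_s}_M^2$. We insert this and the second bound of Lemma~\ref{lem:precon} into \eqref{eq:step}, and remove the conditioning:
\[
\big(\E\norm{x_{s+1}-x_s}_M^2\big)^{1/2}\le9K_s^{-\gamma/2}\big(\E\norm{x_s}_M^2\big)^{1/2}.
\]
By the triangle inequality, the error of \textsc{Freeze} is at most $\prod_s(1+9K_s^{-\gamma/2})-1$. This is below $1/2$ when $K_0$ is large.

Since $s=O(\log K_s)$, Step 2(b) needs $O(\log^2K_s)$ rounds of refinement. Its graph is the contraction of the sampled graph, which is connected because it contains $T_s$. Its right-hand side consists of the sums of $b-M_so_s$ over the nodes. We update the sums of $b$ from level to level. We store each increment $\tilde y_t-Q_t\tilde y_t$ on the nodes of level $t$ only. By following the merges, we find the node and the value of $o_s$ at an end of a kept edge in time $O(s+1)$. So round $s$ takes expected time $O(mK_s^{-\gamma}\log^2K_s)$ outside the calls, and these times sum to $O(m)$. Finally, we form $o_d$ in time $O(\sum_sn_s)=O(n)$ by adding the increments from the last level to the first.
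\end{proof}

\subsection{The Recursion}

We compose Theorem~\ref{thm:vertex} with itself a constant number of times, with a small constant $\eta$. This gives constants $n_*$ and $C\ge1$ with the following property. For $n>n_*$, in expected time $O(m)$ we obtain $Z\succeq0$, $P$ and $S$ with
\begin{equation}\label{eq:vertex}
Z+PS^{-1}P^T\approx_{1/10}M^{-1}.
\end{equation}
Here $S$ is SDDM, has dimension at most $n/256$, and has at most $Cm$ edges. The operators can be applied in time $O(m)$. The constant $C$ may be huge, but we will see that its size does not matter. The solver is in Figure~\ref{fig:solve}, and its threshold $K$ is a constant chosen below.

\begin{figure}[ht]
\begin{algbox}
$\tilde x=\textsc{Solve}(M,b)$, where $M$ has dimension $n$ and $m$ edges.
\begin{enumerate}
\item If $n\le n_*$, return the exact solution.
\item If $m\ge Kn$, return $\textsc{Freeze}(M,b)$, using \textsc{Solve} for its calls.
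\item Otherwise compute $Z$, $P$ and $S$ as in \eqref{eq:vertex}. Obtain $\tilde y$ from two rounds of iterative refinement with \textsc{Solve} on $Sy=P^Tb$. Return $Zb+P\tilde y$.
\end{enumerate}
\end{algbox}
\caption{The linear time solver.}\label{fig:solve}
\end{figure}

\begin{theorem}\label{thm:solver}
There is a randomized algorithm that takes an SDD matrix $M$ with $m$ nonzero entries and no zero row, a vector $b$ in its range, and $0<\eps\le1/2$. It runs in expected time $O(m\log\eps^{-1})$ and returns $\tilde x$ with
\[
\E\norm{\tilde x-M^\dagger b}_M^2\le\eps^2\norm{M^\dagger b}_M^2 .
\]
\end{theorem}

\begin{proof}
Gremban's reduction (see \cite{ST14}) removes positive off-diagonal entries by doubling the dimension. Grounding one vertex in each singular component then leaves an SDDM system. Both steps take linear time and preserve the error guarantee. By iterative refinement, it now suffices to show that \textsc{Solve} has error $1/2$ and expected time $O(m)$ on a graph with $m$ edges.

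Choose $\alpha\in(0,1/2]$ with $C^\alpha\le2$. Let $B=8CK$, and give each call the potential
\[
\Psi(n,m)=m+B\,m^\alpha n^{1-\alpha}.
\]
We claim that the calls made directly by a call of potential $\Psi$ have expected total potential at most $\Psi/2$.

In Step 2, Lemma~\ref{lem:freeze} and the concavity of $m\mapsto m^\alpha$ bound this total by
\[
\Psi\cdot O\Big(\sum_sK_s^{-\alpha\gamma}\log^2K_s\Big).
\]
The implied constant does not depend on $B$ or $K$, and $K_s\ge(4/3)^sK$. We fix $K$ large enough that this is at most $\Psi/2$ and that Lemma~\ref{lem:freeze} applies. In Step 3 we have $m\le Km^\alpha n^{1-\alpha}$, so the total is at most
\[
2\Psi(n/256,Cm)\le2Cm+\tfrac14B\,m^\alpha n^{1-\alpha}\le\tfrac12B\,m^\alpha n^{1-\alpha}.
\]
This proves the claim.

The expected total potential of all calls is therefore at most $2\Psi(n,m)$, which is $O(m)$ because $n\le m$. Each call spends expected time at most a constant times its potential outside its recursive calls. So the expected running time is $O(m)$. In particular, the recursion is finite with probability one.

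For the error, suppose first that the recursive calls have error $1/2$. Then Step 2 has error $1/2$ by Lemma~\ref{lem:freeze}. In Step 3, the vector $\tilde y$ has error $1/4$, and \eqref{eq:vertex} implies $\norm{M^{1/2}PS^{-1/2}}^2\le e^{1/10}$. So the output has error at most $(e^{1/10}-1)+e^{1/10}/4<1/2$.

Now consider the variant of \textsc{Solve} that solves exactly at recursion depth $h$. By induction on $h$ it has error $1/2$. Run with the same random choices, it almost surely agrees with \textsc{Solve} for all large $h$. Fatou's lemma gives the same error bound for \textsc{Solve}.
\end{proof}

\appendix
\section{Making Small Sets Expand}\label{app:trim}

\begin{proof}[Proof of Lemma~\ref{lem:trim}]
Put
\[
\ell=\lceil16(\Delta/\theta)^2\ln(2\sigma)\rceil,\qquad \eta=\frac1{4\ell\sigma},\qquad Q=\frac{\ell+1}\eta=\sigma^{O(1)} .
\]
Let $L$ be the Laplacian of the current graph. The matrix $W=I-L/(2\Delta)$ is symmetric, doubly stochastic and positive semidefinite.

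To \emph{test} a vertex $v$, set $q_0^v=e_v$, and obtain $q_{t+1}^v$ from $Wq_t^v$ by zeroing the entries below $\eta$. Let $N(v)$ be the union of the supports of $q_0^v,\dots,q_\ell^v$. It is connected and has at most $Q$ vertices. Minimize $|\partial S|-\theta|S|/2$ over $S\subseteq N(v)$, which is a minimum cut problem. If the minimum is negative, delete $\partial S$ and set $S$ aside. Otherwise $v$ \emph{passes}. We continue until every remaining vertex passes. This deletes at most $\theta n/2$ edges.

A test takes time $\sigma^{O(1)}$. A remaining vertex $v$ that has passed needs a new test only when an edge incident to $N(v)$ is deleted. So we record, for each vertex $u$, the passed vertices $v$ with $u\in N(v)$. Each such $v$ has $W^t(u,v)\ge\eta$ for some $t\le\ell$, so there are at most $Q$ of them. A deleted edge thus causes at most $2Q$ new tests. At most $n$ tests set something aside. The total time is $n\sigma^{O(1)}$.

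When $v$ passes, Fact~\ref{fact:cheeger}(1) shows that the submatrix $W_{NN}$ on $N=N(v)$ has norm at most $1-\theta^2/(16\Delta^2)$. Since $0\le q_\ell^v\le(W_{NN})^\ell e_v$ entrywise,
\begin{equation}\label{eq:pass}
\norm{q_\ell^v}\le1/(2\sigma).
\end{equation}
Suppose that a set $S$ of at most $\sigma$ remaining vertices has $|\partial S|<\Delta|S|/(2\ell)$. The vector $\sum_{v\in S}q_t^v$ has entries at most $1$. In one step, its mass on $S$ falls by at most $|\partial S|/(2\Delta)$ through the boundary, and by at most $\eta|S|^2$ through truncation. After $\ell$ steps that mass is still at least $|S|/2$. So some $q_\ell^v$ has mass at least $1/2$ on $S$, and hence norm at least $1/(2\sqrt\sigma)$. This contradicts \eqref{eq:pass}. Fact~\ref{fact:cheeger}(1), with $h=\Delta/(2\ell)$, now gives the required inequality on the remaining vertices.

Each set $S$ that was set aside has at most $Q$ vertices. Split it recursively using Fact~\ref{fact:cheeger}(2) with $h=\theta/(2\log_2Q)$. A vertex is on the smaller side at most $\log_2Q$ times, so this deletes at most $\theta|S|/2$ more edges. It takes time $\sigma^{O(1)}$. Each resulting component with more than one vertex has second eigenvalue $\lambda_2=\Omega(\theta^2/(\Delta\log^2\sigma))$. A vector $f$ supported on at most half of that component has energy at least $\lambda_2\norm{f}^2/2$. As $\theta\le\Delta$, summing over the components proves the lemma.
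\end{proof}

\end{document}
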